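\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\I}{\mathcal I}
\newcommand{\NN}{\mathcal N}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\T}{{\!\top}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Scaling limits for Hawkes processes with volatility feedback\\ and uniqueness in law for stochastic Volterra and heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the macroscopic limit of Hawkes price models whose baseline reacts to past price moves through a square integrable kernel, for one asset, several assets or a continuum of assets. The limit solves a stochastic Volterra equation which is in general neither Markovian, nor affine, nor Lipschitz, and the difficulty is to show that such an equation determines a law. We prove that it does whenever the diffusion matrix is bounded, uniformly elliptic and H\"older continuous of \emph{any} positive order. In particular, the stochastic heat equation $\partial_tu=\frac12\partial_z^2u+\sigma(u)\dot W$ on $\R$ is weakly well posed for every such $\sigma$, and so is the rough Volterra equation with kernel $t^{H-1/2}$ for every $H>0$. The general results known to us required a H\"older exponent above $3/4$ and above $1/(1+2H)$ respectively. The proof compares two solutions through finitely many noisy observations, and uses the Gaussian information in these observations as a Lyapunov function.
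\end{abstract}

\section{Introduction}

\subsection{Motivation and setting}

A tick-by-tick price model should turn into a continuous one when it is observed on a long time scale. Bacry, Delattre, Hoffmann and Muzy \cite{BDHM} established this for prices
$$S=(N_1-N_2,\dots,N_{d-1}-N_d)$$
built on a Hawkes process $N$ with constant baseline $\mu$ and stable kernel $\phi$. The limit is a Brownian motion, and its covariance is an explicit function of $\mu$ and $\int\phi$.

The volatility of this limit is constant. Observed volatility is rough \cite{GJR} and is largely explained by past price moves \cite{GL}. Much of the later theory therefore asks which stochastic volatility models arise from Hawkes dynamics. Linear processes at or near criticality lead to square-root equations \cite{JR15,JR16,HX,Xu}; see \cite{GWZ} for a space-time version. These equations are affine, and their law is characterised by a Riccati equation \cite{ALP}. Models in which past returns act on the intensity \cite{BDB,DJR} leave the affine class. In this paper we consider intensities of the form
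\begin{equation}\label{intro1}
\lambda_t=\mu(Y_t)+\int_{(0,t)}\phi(t-s)\,dN_s,
\end{equation}
where $Y$ is a weighted sum of past price increments and $\mu$ is a nonlinear function. After rescaling, the limit points solve an equation of the type
\begin{equation}\label{intro2}
Y_t=g(t)+\int_0^tK(t-s)\,\sigma(Y_s)\,dW_s .
\end{equation}
When the number of assets grows, they solve its space-time analogue. The basic example is the stochastic heat equation
\begin{equation}\label{she}
\partial_tu=\tfrac12\partial_z^2u+\sigma(u)\dot W,\qquad z\in\R .
\end{equation}
A scaling limit exists only if all limit points have the same law, so one needs uniqueness in law for these equations.

For $K=1$, the theory of Stroock and Varadhan \cite{SV} shows that non-degenerate noise gives uniqueness in law with almost no smoothness. No comparable result has been available for \eqref{intro2} or \eqref{she}. Suppose that $\sigma$ is $\gamma$-H\"older. For $K(t)=t^{H-1/2}$, Mytnik and Salisbury \cite{MS} prove pathwise uniqueness when $\gamma>1/(1+2H)$, see also \cite{PS}. For the empirical value $H\approx0.1$ this means $\gamma>5/6$. For \eqref{she}, Mytnik and Perkins \cite{MP} prove pathwise uniqueness when $\gamma>3/4$. The coupling method of Kulik and Scheutzow \cite{KS} exploits non-degeneracy. It was applied to Volterra equations by Hamaguchi \cite{Ham} and to the heat equation by Han \cite{Han}, but it meets the same thresholds. Below them, uniqueness in law is known for special coefficients that admit a dual process \cite{Myt,AT}. Bass and Perkins \cite{BP12} obtain it for a class of parabolic equations whose coefficient depends on the solution in a smoothed, non-local way. To our knowledge, the case of a general non-degenerate H\"older coefficient has remained open for both equations.

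Pathwise arguments cannot settle it. Pathwise uniqueness may fail for a non-degenerate H\"older coefficient even when $K=1$ \cite{Bar}. It has also recently been shown to fail in the rough Heston model \cite{Neu,Hub}.

\subsection{Main results and organisation of the paper}

Section \ref{sec:model} defines Hawkes processes with feedback. Section \ref{sec:uniq} contains the main result, Theorem \ref{thm:uniq}. It concerns the equation
$$X(p)=g(p)+\int K(p,q)\,\sigma(q,X(q))\,W(dq),$$
where $p,q$ are space-time points, $W$ is a white noise and $K$ is causal. The theorem says that this equation is weakly well posed as soon as $\sigma\sigma^\T$ is bounded, uniformly elliptic and H\"older continuous. The exponent is arbitrary, and the kernel is subject only to a square integrability condition. Equations \eqref{intro2} and \eqref{she} are special cases (Corollaries \ref{cor:sve} and \ref{cor:she}).

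In Section \ref{sec:clt} we deduce a functional central limit theorem for \eqref{intro1}, Theorem \ref{thm:clt}. The covariance formula of \cite{BDHM} survives as a formula for the \emph{spot} covariance, with $\mu$ replaced by $\mu(Y)$. Section \ref{sec:appl} applies this to rough volatility, to stochastic correlation and to a curve of assets.

The idea behind Theorem \ref{thm:uniq} is as follows. We test a solution by observing finitely many linear functionals of its martingale part, blurred by Gaussian noise. Each test has a size $\I$, which is twice the information that the observation would carry if the martingale were Gaussian. It\^o's formula expresses a test through tests at earlier times that contain one more observation, needed to evaluate the coefficient. The dimension thus grows without bound. However, $\I$ is used up at exactly the rate at which new observations are requested, while an observation of precision $\epsilon$ adds only $O(\log(1/\epsilon))$ to it. For a H\"older coefficient, such an observation is requested with a weight that is a power of $\epsilon$. This yields a contraction in a norm weighted by $e^{-\delta\I}$, with constants that do not depend on the dimension.

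Several ingredients are classical. Perturbing a Gaussian model, and contracting the difference of two solutions, goes back to \cite{SV}; see also \cite{BP09}. Closing an equation by enlarging the family of test functions is the principle of duality \cite{Myt,AT}, and a related Fourier argument in finite dimension appears in \cite{KK}. Log-determinants are a familiar potential in sequential estimation \cite{APS}. The passage from martingales to prices in Section \ref{sec:proof2} follows \cite{BDHM}.

Section \ref{sec:prep} gathers preliminary lemmas. Theorems \ref{thm:uniq} and \ref{thm:clt} are proved in Sections \ref{sec:proof1} and \ref{sec:proof2}, and the remaining statements in an appendix.

\section{Hawkes processes with feedback}\label{sec:model}

Let $Z$ be a Borel subset of a Euclidean space, with a $\sigma$-finite measure $m$. It labels groups of assets. A single point of mass one corresponds to the setting of \cite{BDHM}. We put
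$$E=[0,1]\times Z,\qquad E_t=[0,t]\times Z,$$
we write $p=(t,z)$ and $q=(s,z')$ for points of $E$, and we set $dp=dt\,m(dz)$. The symbol $|\cdot|$ denotes the Euclidean norm of vectors and matrices, and $\|\cdot\|$ the norm of $L^2(E)$.

Fix an even integer $d$ and an integer $k\ge1$. Let $A$ be the matrix such that $Ax=(x_1-x_2,\dots,x_{d-1}-x_d)$. Let $\phi$ be a $d\times d$ matrix of non-negative integrable functions on $\R_+$, and let $\mu:\R^k\to\R_+^d$ be bounded and Borel.

For each $T\ge1$ we are given finitely many disjoint cells $Z_j\subset Z$, with a common measure $m_T\in(0,1]$. We are also given Borel functions $g^T:E\to\R^k$ and $K^T:E\times E\to\R^{k\times d/2}$, with $K^T(p,q)=0$ unless $s<t$. In each space variable, they are constant on every cell and vanish outside the cells. Their values are written $g^T(t,j)$ and $K^T(t,j;s,l)$.

\begin{definition}\label{def:hawkes}
A Hawkes process with feedback is a family $(N^j)$ of $d$-dimensional counting processes on $[0,T]$, no two coordinates of which jump together, with intensities
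$$\lambda^j_t=\mu(Y^j_t)+\int_{(0,t)}\phi(t-s)\,dN^j_s ,$$
where $S^j=AN^j$ and
$$Y^j_t=g^T\big(\tfrac tT,j\big)+\sqrt{\tfrac{m_T}{T}}\,\sum_l\int_{(0,t)}K^T\big(\tfrac tT,j;\tfrac sT,l\big)\,dS^l_s .$$
\end{definition}

Since $\mu$ is bounded, this process is obtained by thinning independent linear Hawkes processes with a constant baseline, as in \cite{BM}. In particular it exists and does not explode.

\section{Uniqueness in law for the limit equation}\label{sec:uniq}

In this section $d$ is any positive integer. Let $g:E\to\R^k$, $K:E\times E\to\R^{k\times d}$ and $\sigma:E\times\R^k\to\R^{d\times d}$ be Borel, and put $a=\sigma\sigma^\T$. We study
\begin{equation}\label{eq:main}
X(p)=g(p)+\int_EK(p,q)\,\sigma(q,X(q))\,W(dq)
\end{equation}
under two assumptions.

\medskip\noindent
\textbf{(A1)} \emph{We have $K(p,q)=0$ unless $s<t$. The quantity
$$\kappa(\tau)=\sup_{p=(t,z)}\int_{\{q:\ t-\tau<s<t\}}|K(p,q)|^2\,dq$$
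is finite for every $\tau$ and tends to $0$ as $\tau\to0$.}

\medskip\noindent
\textbf{(A2)} \emph{There are $0<a_0\le a_1$, $L<\infty$ and $\gamma\in(0,1]$ such that, for all $p,x,y$,}
$$a_0\Id\le a(p,x)\le a_1\Id,\qquad |a(p,x)-a(p,y)|\le L|x-y|^\gamma .$$

A \emph{solution} consists of a filtered probability space, a $d$-dimensional white noise $W$ on $E$ relative to the filtration \cite{Wal}, and a predictable field $X$ that satisfies \eqref{eq:main} almost surely for each $p$. Let $\HH^n$ be the space of square integrable functions from $E$ to $\R^{n\times d}$. To a solution we attach the continuous martingales
$$M_t(v)=\int_{E_t}v(q)\,\sigma(q,X(q))\,W(dq),\qquad v\in\HH^n .$$
With $K_p=K(p,\cdot)\in\HH^k$, they satisfy
\begin{equation}\label{eq:mp}
\langle M(v)\rangle_t=\int_{E_t}v(p)\,a(p,X(p))\,v(p)^\T dp,\qquad X(p)=g(p)+M_1(K_p).
\end{equation}
Conversely, suppose that continuous martingales $M(v)$, linear in $v$, and a predictable field $X$ satisfy \eqref{eq:mp}. Then $\sigma^{-1}\cdot M$ is a white noise by L\'evy's theorem, and we obtain a solution. \emph{Uniqueness in law} means that the finite-dimensional laws of $M$, and hence those of $X$, are the same for all solutions.

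\begin{theorem}\label{thm:uniq}
Assume \textup{(A1)} and \textup{(A2)}. Then \eqref{eq:main} has a solution, and it is unique in law.
\end{theorem}

The horizon $1$ can be replaced by any other by a change of time unit. Taking for $Z$ a point and then the real line, we obtain two corollaries.

\begin{corollary}\label{cor:sve}
Let $K\in L^2([0,1];\R^{k\times d})$, let $g$ be Borel, let $b:[0,1]\times\R^k\to\R^d$ be bounded and Borel, and assume \textup{(A2)}. Then
$$X_t=g(t)+\int_0^tK(t-s)\big(b(s,X_s)\,ds+\sigma(s,X_s)\,dW_s\big)$$
has a weak solution, and it is unique in law.
\end{corollary}

\begin{corollary}\label{cor:she}
Let $\sigma:\R\to\R$ be H\"older continuous of some order $\gamma>0$, with $0<\inf\sigma\le\sup\sigma<\infty$. For every Borel initial condition of at most exponential growth, the stochastic heat equation \eqref{she} has a mild solution, and it is unique in law. The same holds for systems, with a coefficient $\sigma(t,z,u)$ that satisfies \textup{(A2)}.
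\end{corollary}

The global bounds on $a$ can be relaxed for solutions with bounded paths.

\begin{corollary}\label{cor:loc}
Assume \textup{(A1)}, and assume that \textup{(A2)} holds on every ball $\{|x|\le R\}$, with constants depending on $R$. Then uniqueness in law holds among the solutions of \eqref{eq:main} whose paths are almost surely bounded on $E$.
\end{corollary}

\begin{remark}
Corollary \ref{cor:loc} covers the continuous solutions of \eqref{intro2}, and of the heat equation on a compact interval, for every positive locally H\"older $\sigma$, such as $\sigma(x)=1+|x|^\gamma$. Assumption (A1) also holds for the one-dimensional wave equation and for equations with finitely many delays.
\end{remark}

\begin{remark}
Ellipticity cannot simply be dropped: uniqueness in law fails for \eqref{she} with $\sigma(u)=|u|^\gamma$ and $0<\gamma<3/4$ \cite{MMP}. By \cite{Bar}, the conclusion cannot be upgraded to pathwise uniqueness. We do not treat degenerate coefficients of square-root type, and we do not know whether mere continuity of $a$ is enough.
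\end{remark}

\section{Functional central limit theorem}\label{sec:clt}

We return to Definition \ref{def:hawkes}. Let $J$ be the permutation matrix that exchanges the coordinates $2i-1$ and $2i$ for every $i$, so that $Ax=0$ if and only if $Jx=x$. Let $\Pi_T$ be the operator that replaces a function on $Z$ by its average on each cell, and by $0$ outside the cells. We assume the following.

\medskip\noindent
\textbf{(A3)} \emph{The matrix $\int_0^\infty\phi$ has spectral radius less than $1$. The function $\mu$ is H\"older continuous of some positive order, and its coordinates are bounded and bounded away from $0$. Moreover $J\phi=\phi J$ and $J\mu=\mu$.}

\medskip\noindent
\textbf{(A4)} \emph{As $T\to\infty$, $\Pi_T\to\Id$ strongly on $L^2(m)$. There are a Borel function $g$ and a kernel $K$ satisfying \textup{(A1)} such that $g^T(p)\to g(p)$ and $\|K^T_p-K_p\|\to0$ for almost every $p$.}

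\medskip
The conditions involving $J$ say that upward and downward moves play symmetric roles. Set
$$\Gamma=\Big(\Id-\int_0^\infty\phi\Big)^{-1},\qquad \Sigma(y)=\diag\big(\Gamma\mu(y)\big).$$
For a Borel set $B\subset Z$ of finite measure, the rescaled price of $B$ is
$$S^T_t(B)=\sqrt{\tfrac{m_T}{T}}\,\sum_j\frac{m(B\cap Z_j)}{m_T}\,S^j_{Tt},\qquad t\in[0,1].$$
When $Z$ is a point, this is $T^{-1/2}S_{Tt}$.

\begin{theorem}\label{thm:clt}
Assume \textup{(A3)} and \textup{(A4)}. The equation
\begin{equation}\label{eq:limit}
Y(p)=g(p)+\int_EK(p,q)\,A\,\Gamma\,\Sigma(Y(q))^{1/2}\,W(dq)
\end{equation}
has a solution, unique in law. As $T\to\infty$, the processes $S^T(B)$ converge in law for the Skorokhod topology, jointly for finitely many sets $B$, to
$$S_t(B)=\int_{[0,t]\times B}A\,\Gamma\,\Sigma(Y(q))^{1/2}\,W(dq),\qquad t\in[0,1].$$
\end{theorem}

\begin{remark}
For constant $\mu$ and a one-point $Z$, this is the diffusion limit of \cite{BDHM} for symmetric price models. In general, \eqref{eq:limit} reads $Y=g+\int K\,dS$, so the limit is a path-dependent volatility model. No smallness condition is imposed on the feedback.
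\end{remark}

\section{Application to financial statistics}\label{sec:appl}

\subsection{Microstructure noise and rough volatility}

Take a single asset $S=N_1-N_2$, with
$$\lambda_{1,t}=\nu(Y_t)+\int_{(0,t)}\varphi(t-s)\,dN_{2,s},\qquad
\lambda_{2,t}=\nu(Y_t)+\int_{(0,t)}\varphi(t-s)\,dN_{1,s},$$
and
$$Y_t=T^{-H}\int_{(0,t)}f(t-s)\,dS_s .$$
The kernel $\varphi\ge0$ produces mean reversion at the tick scale, and we assume $\alpha=\int\varphi<1$. The kernel $f$ is bounded and Borel, with $f(t)\sim t^{H-1/2}$ at infinity for some $H\in(0,1/2)$.

\begin{prop}\label{prop:rough}
Let $\nu$ be H\"older continuous, bounded and bounded away from $0$. Then $(T^{-1/2}S_{Tt})_{t\in[0,1]}$ converges in law to the solution, unique in law, of
$$dS_t=\sigma\Big(\int_0^t(t-s)^{H-1/2}\,dS_s\Big)\,dW_t,\qquad S_0=0,\qquad
\sigma(y)^2=\frac{2\nu(y)}{(1-\alpha)(1+\alpha)^2}.$$
\end{prop}

\begin{remark}
A decreasing $\nu$ gives a leverage effect. A concave response to the size of recent moves, such as $\nu(y)=\nu_0+\min(|y|,R)^{1/2}$, lies below the threshold $1/(1+2H)$ for every $H<1/2$. Proposition \ref{prop:rough} shows that it still defines a single macroscopic model.
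\end{remark}

\subsection{Stochastic correlation for two assets}

Let $Z$ be a point, $d=4$ and $\mu=(\mu_1,\mu_1,\mu_3,\mu_3)$. As in the bivariate model of \cite{BDHM}, let the only non-zero kernels be $\phi_{13}=\phi_{24}$ and $\phi_{31}=\phi_{42}$. Denote their integrals by $\alpha_1$ and $\alpha_2$, with $\alpha_1\alpha_2<1$. Put $\nu_1=\mu_1+\alpha_1\mu_3$ and $\nu_2=\mu_3+\alpha_2\mu_1$. Under (A3) and (A4), Theorem \ref{thm:clt} gives a limit whose spot covariance is
$$A\Gamma\Sigma\Gamma^\T A^\T=\frac{2}{(1-\alpha_1\alpha_2)^3}
\begin{pmatrix}\nu_1+\alpha_1^2\nu_2&\alpha_2\nu_1+\alpha_1\nu_2\\ \alpha_2\nu_1+\alpha_1\nu_2&\alpha_2^2\nu_1+\nu_2\end{pmatrix},$$
evaluated at $Y_t$. The macroscopic correlation is therefore a function of the ratio $\mu_1(Y_t)/\mu_3(Y_t)$.

\subsection{A curve of assets}

Let $Z=\R$ index a family of contracts. Each cell carries a copy of the pair $(N_1,N_2)$ of Section 5.1, with the same $\nu$ and $\varphi$. The cells are consecutive intervals of length $m_T\to0$, centred at points $z_j$, whose union exhausts $\R$. Let $K$ be the heat kernel, and take $g^T=0$ and $K^T(t,j;\cdot)=\Pi_TK((t,z_j),\cdot)$. Thus the signal created by a price move spreads to neighbouring contracts.

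\begin{prop}\label{prop:curve}
With $\nu$ and $\sigma$ as in Proposition \ref{prop:rough}, the processes $S^T(B)$ converge in law to $\int_{[0,\cdot]\times B}\sigma(u)\,dW$, where $u$ is the solution of \eqref{she} started from $0$.
\end{prop}

\section{Preparation for the proofs}\label{sec:prep}

For a positive semi-definite matrix $C$, let $G_C$ denote convolution with the centred Gaussian law of covariance $C$. On $\R^k$ we abbreviate $G_{u\Id}$ to $G_u$. Assumptions (A1) and (A2) are in force.

\begin{lemma}\label{lem:split}
There are Borel functions $b_u$, $u>0$, with values in the symmetric matrices, such that $|b_u|\le c\,u^{\gamma/2-1}$ and, for all $\eta>0$ and $p\in E$,
$$a(p,\cdot)=G_\eta\,a(p,\cdot)+\int_0^{\eta/2}G_u\,b_u(p,\cdot)\,du .$$
The constant $c$ depends only on $k$ and $L$.
\end{lemma}

\begin{proof}
Omit $p$ and put $b_u=-\Delta G_ua$. With $\zeta$ a standard Gaussian vector in $\R^k$,
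$$\Delta G_ua(x)=u^{-1}\,\E\big[(|\zeta|^2-k)\big(a(x+\sqrt u\,\zeta)-a(x)\big)\big],$$
which gives the bound. Since $\frac d{du}G_{2u}a=\Delta G_{2u}a=-G_ub_u$, the identity follows by integration.
\end{proof}

The next lemma rewrites second derivatives of a Gaussian convolution. It is essential that its constants do not depend on $n$.

\begin{lemma}\label{lem:gauss}
Let $C$ be a positive definite $n\times n$ matrix, and let $w$ be an $n\times d$ matrix with $\tr(w^\T C^{-1}w)=1$. Put $C^-=C-\frac12ww^\T$. For a symmetric $d\times d$ matrix $b$, put $D_b=\frac12\tr(wbw^\T\nabla^2)$. Then $C^-$ is positive definite and
\begin{equation}\label{eq:det}
\det C^-\ge\tfrac12\det C .
\end{equation}
Moreover, let $h:\R^n\to[-1,1]$ be Borel. Then
\begin{equation}\label{eq:signed}
D_bG_Ch=G_{C^-}h_b\qquad\text{with }|h_b|\le c\,|b| .
\end{equation}
If $b$ is positive semi-definite and $r>0$, we also have
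\begin{equation}\label{eq:positive}
D_bG_Ch=r\,G_C\big(G_{wbw^\T/r}h\big)-r\,G_Ch+G_{C^-}h_{b,r}\qquad\text{with }|h_{b,r}|\le c\,|b|^2/r .
\end{equation}
The functions $h_b(x)$ and $h_{b,r}(x)$ are Borel in $(b,x)$, and $c$ depends only on $d$.
\end{lemma}

\begin{proof}
The eigenvalues $\beta_i$ of $C^{-1/2}ww^\T C^{-1/2}$ are non-negative and sum to $1$. Hence $C^-$ is positive definite, and $\det C^-/\det C=\prod_i(1-\beta_i/2)\ge1/2$.

Let $\pi$ be the centred Gaussian density on $\R^d$ with covariance $\frac12\Id$. Then
$$G_Ch(x)=\int_{\R^d}(G_{C^-}h)(x+wy)\,\pi(y)\,dy .$$
For smooth $f$, we have $(D_bf)(x+wy)=\frac12\tr(b\nabla_y^2)[f(x+wy)]$. Integrating by parts in $y$, we get for $i=1,2$
$$D_b^iG_Ch=G_{C^-}h^{(i)},\qquad h^{(i)}(x)=\int_{\R^d}h(x+wy)\,\big(\tfrac12\tr(b\nabla^2)\big)^i\pi(y)\,dy ,$$
and $|h^{(i)}|\le c|b|^i$. This proves \eqref{eq:signed}.

For $b\ge0$, the $i$-th derivative of $s\mapsto G_{C+swbw^\T}h$ is $G_{swbw^\T}D_b^iG_Ch$. Taylor's formula on $[0,1/r]$ gives \eqref{eq:positive}, with
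\[
h_{b,r}=-\int_0^{1/r}(1-rs)\,G_{swbw^\T}h^{(2)}\,ds .\qedhere
\]
\end{proof}

We now define the information. Fix a time window $(t_0,t_1]$ with $t_1-t_0\le\tau$. For $v\in\HH^n$ and a positive definite $n\times n$ matrix $C$, set
$$Q(v)=\int_{(t_0,t_1]\times Z}vv^\T dp,\qquad \I(v,C)=\log\frac{\det(C+Q(v))}{\det C}\ \ge0 .$$
We write $(v;v')$ for the matrix function obtained by placing $v$ above $v'$, and $C\oplus C'$ for a block diagonal matrix.

\begin{lemma}\label{lem:info}
For $p=(t,z)$ with $t\in(t_0,t_1]$ and for $u>0$,
$$\I\big((v;K_p),\,C\oplus u\Id\big)\le\I(v,C)+k\log\big(1+\kappa(\tau)/u\big).$$
\end{lemma}

\begin{proof}
By Fischer's inequality, the determinant of a positive definite block matrix is at most the product of the determinants of its diagonal blocks. The left-hand side is therefore at most $\I(v,C)+\log\det(\Id+Q(K_p)/u)$. By (A1), each of the $k$ eigenvalues of $Q(K_p)$ is at most $\kappa(\tau)$.
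\end{proof}

The last lemma is a standard compactness statement. For each $T$, consider square integrable martingales $M^T(v)$, $v\in\HH^1$, defined on a common filtration, null at $0$ and linear in $v$. Consider also a measurable random field $X^T$. We extend $M^T$ to $\HH^n$ row by row. We call $(M^T,X^T)$ an \emph{approximate solution} if, as $T\to\infty$:
\begin{enumerate}
\item[(i)] $\E\langle M^T(v)\rangle_1\le c\|v\|^2$, with $c$ independent of $T$ and $v$;
\item[(ii)] $\langle M^T(v)\rangle_t-\int_{E_t}v\,a(p,X^T(p))\,v^\T dp\to0$ in probability, for all $v$ and $t$;
\item[(iii)] for bounded $v$, the jumps of $M^T(v)$ are bounded by constants that tend to $0$;
\item[(iv)] $X^T(p)-g(p)-M^T_1(K_p)\to0$ in probability, for almost every $p$.
\end{enumerate}

\begin{lemma}\label{lem:limit}
Let $(M^T,X^T)$ be an approximate solution. Every sequence $T\to\infty$ has a subsequence along which, for all $n$ and all $v\in\HH^n$, the process $M^T(v)$ converges in law for the Skorokhod topology to $M(v)$, where $M$ is attached to a solution of \eqref{eq:main}.
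\end{lemma}

\begin{proof}
Let $(e_i)$ be an orthonormal basis of $\HH^1$ made of bounded functions. By (ii) and (A2), the increasing processes $\langle M^T(e_i)\rangle$ are $C$-tight. By (iii) and \cite[Theorem VI.4.13]{JS}, so are the $M^T(e_i)$. Extract a subsequence along which they converge jointly. By (i), the limits $M(e_i)$ are continuous square integrable martingales in their joint filtration, and $\E|\sum_ix_iM_1(e_i)|^2\le c\sum_ix_i^2$. Define $M(v)=\sum_i\langle v,e_i\rangle M(e_i)$. By (i) and Doob's inequality, the joint convergence extends to all $v$.

Put $X(p)=g(p)+M_1(K_p)$. For $p=(t,z)$, the increment of $\langle M^T(K_p)\rangle$ after time $t$ tends to $0$ by (ii). Hence $M_1(K_p)=M_t(K_p)=\sum_i\langle K_p,e_i\rangle M_t(e_i)$. The partial sums of this series are predictable fields, so $X$ has a predictable version.

Consider the integral in (ii), and replace $X^T(p)$ by $g(p)+\sum_{i\le I}\langle K_p,e_i\rangle M^T_1(e_i)$. By (i), (iv), (A2) and dominated convergence, the error tends to $0$ in $L^1(P)$ when $T\to\infty$ and then $I\to\infty$. The new integral is a continuous function of finitely many variables $M_1^T(e_i)$. The same approximation applies to $X$. Therefore $\langle M^T(v)\rangle_t$ converges in law to $\int_{E_t}v\,a(p,X(p))\,v^\T dp$, jointly with the martingales.

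For bounded $v$, conditions (i) and (iii) give $[M^T(v)]_t-\langle M^T(v)\rangle_t\to0$ in $L^2(P)$. Quadratic variations of local martingales with uniformly bounded jumps converge jointly with the martingales \cite[Section VI.6]{JS}. This proves \eqref{eq:mp} for bounded $v$, and the general case follows by density.
\end{proof}

\section{Proof of Theorem \ref{thm:uniq}}\label{sec:proof1}

Replacing $\sigma$ by $a_0^{-1/2}\sigma$ and $K$ by $a_0^{1/2}K$, we may assume that $a\ge\Id$.

A \emph{test} is a triple $(v,C,h)$ where, for some $n\ge1$, $v\in\HH^n$, $C$ is a positive definite $n\times n$ matrix and $h:\R^n\to[-1,1]$ is Borel. Its value on a solution is
$$\Phi(v,C,h)=\E\big[G_Ch(M_1(v))\big]\in[-1,1].$$
Given a test, we put, for $p=(t,z)$,
$$v^t=v\one_{E_t},\qquad C_t=C+\int_{E\setminus E_t}vv^\T dq,\qquad \rho(p)=\tr\big(v(p)^\T C_t^{-1}v(p)\big).$$
Jacobi's formula gives
\begin{equation}\label{eq:jacobi}
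-\frac d{dt}\log\det C_t=\int_Z\rho(t,z)\,m(dz)\qquad\text{for almost every }t .
\end{equation}
Where $\rho(p)>0$, we also put
$$w_p=v(p)/\sqrt{\rho(p)},\qquad C_p^-=C_t-\tfrac12w_pw_p^\T,\qquad \bar v_p=(v^t;K_p)\in\HH^{n+k}.$$
Lemma \ref{lem:gauss} applies to the pair $(C_t,w_p)$.

\begin{lemma}\label{lem:evol}
Let $r,\eta>0$ and let $(v,C,h)$ be a test. For every solution, the function $F(t)=\Phi(v^t,C_t,h)$ is absolutely continuous, and
\begin{equation}\label{eq:evol}
F'(t)=\int_Z\rho(p)\,\big(R(p)-rF(t)\big)\,m(dz)\qquad\text{for almost every }t,
\end{equation}
where
\begin{align*}
R(p)={}&r\,\Phi\big(\bar v_p,\,C_t\oplus\eta\Id,\,h_{1,p}\big)+\frac{c_1}r\,\Phi\big(\bar v_p,\,C_p^-\oplus\eta\Id,\,h_{2,p}\big)\\
&+c_1\int_0^{\eta/2}u^{\gamma/2-1}\,\Phi\big(\bar v_p,\,C_p^-\oplus u\Id,\,h_{3,p,u}\big)\,du .
\end{align*}
The functions $h_{1,p}$, $h_{2,p}$ and $h_{3,p,u}$ take values in $[-1,1]$ and do not depend on the solution. The constant $c_1$ depends only on $d$, $k$ and the constants in \textup{(A2)}.
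\end{lemma}

\begin{proof}
We have $M_1(v^t)=M_t(v)$. On the set of matrices $C'\ge C$, the function $(C',x)\mapsto G_{C'}h(x)$ is smooth with bounded derivatives, and its derivative in $C'$ is $\frac12\nabla^2G_{C'}h$. It\^o's formula for $G_{C_t}h(M_t(v))$ and \eqref{eq:mp} give
$$F'(t)=\int_Z\rho(p)\,\E\big[(D_{a(p,X(p))-\Id}\,G_{C_t}h)(M_t(v))\big]\,m(dz),$$
where $D_b$ is the operator of Lemma \ref{lem:gauss} with $w=w_p$.

Fix $p$. Put $\beta(y)=a(p,g(p)+y)-\Id\ge0$ and $\beta_u(y)=b_u(p,g(p)+y)$. By Lemma \ref{lem:split} and \eqref{eq:mp},
$$a(p,X(p))-\Id=(G_\eta\beta)(M_1(K_p))+\int_0^{\eta/2}(G_u\beta_u)(M_1(K_p))\,du .$$
The operator $D_b$ is linear in $b$, so it can be moved inside the Gaussian averages over $y$. We apply \eqref{eq:positive} to $b=\beta(y)$ and \eqref{eq:signed} to $b=\beta_u(y)$. For $(x,y)\in\R^n\times\R^k$, define
\begin{gather*}
h_{1,p}(x,y)=G_{w_p\beta(y)w_p^\T/r}\,h(x),\qquad h_{2,p}(x,y)=\frac r{c_1}\,h_{\beta(y),r}(x),\\
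h_{3,p,u}(x,y)=\frac{u^{1-\gamma/2}}{c_1}\,h_{\beta_u(y)}(x).
\end{gather*}
The first function is bounded by $1$, being an average of $h$. The other two are bounded by $1$ for a suitable $c_1$, by Lemmas \ref{lem:split} and \ref{lem:gauss}. Convolving in $x$ with covariance $C'$ and in $y$ with covariance $u\Id$ amounts to applying $G_{C'\oplus u\Id}$. Since $(M_t(v),M_1(K_p))=M_1(\bar v_p)$, taking expectations gives \eqref{eq:evol}.
\end{proof}

Note that the first term of $R$ has coefficient exactly $r$, which matches the term $-rF$. This is what allows $a$ to have an arbitrarily large oscillation.

\medskip
We now choose the parameters. Put
$$\delta=\frac{\gamma}{4k},\qquad \chi_\tau(u)=\Big(1+\frac{\kappa(\tau)}u\Big)^{\gamma/4},$$
and
$$\Theta=r\,\chi_\tau(\eta)+\frac{2c_1}r\,\chi_\tau(\eta)+2c_1\int_0^{\eta/2}u^{\gamma/2-1}\chi_\tau(u)\,du .$$
The integral is finite, because the integrand is $O(u^{\gamma/4-1})$ near $0$. First take $r$ large and $\eta$ small, so that
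$$\frac{2c_1}r+2c_1\int_0^{\eta/2}u^{\gamma/2-1}\,du<\delta .$$
As $\tau\to0$, $\chi_\tau$ decreases to $1$ by (A1). By dominated convergence, we can then fix $\tau>0$ such that
\begin{equation}\label{eq:Theta}
\Theta<r+\delta .
\end{equation}

\begin{lemma}\label{lem:step}
Let $0\le t_0<t_1\le1$ with $t_1-t_0\le\tau$. If two solutions give the same value to every test with $v$ supported in $E_{t_0}$, then they give the same value to every test with $v$ supported in $E_{t_1}$.
\end{lemma}

\begin{proof}
Denote by $\widehat\Phi$, $\widehat F$ and $\widehat R$ the differences of $\Phi$, $F$ and $R$ between the two solutions. Let $\I$ be the information of the window $(t_0,t_1]$. Set
$$\NN=\sup\,e^{-\delta\I(v,C)}\,\big|\widehat\Phi(v,C,h)\big| ,$$
where the supremum is over all tests, of all dimensions, with $v$ supported in $E_{t_1}$. Since $\I\ge0$, we have $\NN\le2$.

Fix such a test. For $t\in[t_0,t_1]$ we have $Q(v^t)=C_{t_0}-C_t$, so that
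$$\ell(t):=\I(v^t,C_t)=\log\det C_{t_0}-\log\det C_t .$$
Thus $\ell(t_0)=0$ and $\ell(t_1)=\I(v,C)$. By \eqref{eq:jacobi}, $\ell'(t)=\int_Z\rho(t,z)\,m(dz)$.

Let $p=(t,z)$ with $t\in(t_0,t_1]$ and $\rho(p)>0$. Since $C_p^-+Q(v^t)\le C_{t_0}$, inequality \eqref{eq:det} gives
$$\I(v^t,C_p^-)\le\ell(t)+\log2 .$$
Lemma \ref{lem:info} and the equality $k\delta=\gamma/4$ now yield, for every $u>0$,
$$e^{\delta\I(\bar v_p,\,C_t\oplus u\Id)}\le e^{\delta\ell(t)}\chi_\tau(u),\qquad
e^{\delta\I(\bar v_p,\,C_p^-\oplus u\Id)}\le2\,e^{\delta\ell(t)}\chi_\tau(u).$$
The function $\bar v_p$ is supported in $E_t\subset E_{t_1}$. So every test that appears in $R(p)$ is included in the supremum defining $\NN$, and
$$|\widehat R(p)|\le\NN\,\Theta\,e^{\delta\ell(t)} .$$

By \eqref{eq:evol}, $\widehat F'=-r\ell'\widehat F+\int_Z\rho\,\widehat R\,dm$. By hypothesis, $\widehat F(t_0)=0$. Solving this linear equation, we obtain
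\begin{align*}
\big|\widehat\Phi(v,C,h)\big|=|\widehat F(t_1)|
&\le\NN\,\Theta\int_{t_0}^{t_1}e^{-r(\ell(t_1)-\ell(t))}\,e^{\delta\ell(t)}\,\ell'(t)\,dt\\
&\le\frac{\Theta}{r+\delta}\,\NN\,e^{\delta\I(v,C)} .
\end{align*}
Taking the supremum gives $\NN\le\frac{\Theta}{r+\delta}\NN$. Since $\NN$ is finite, \eqref{eq:Theta} forces $\NN=0$.
\end{proof}

\begin{proof}[Completion of proof of Theorem \ref{thm:uniq}]
A test supported in $E_0$ has the value $G_Ch(0)$ for every solution. Applying Lemma \ref{lem:step} finitely many times, we see that any two solutions agree on all tests. Take $h$ continuous and let $C\to0$. This shows that the law of $M_1(v)$ is the same for all solutions, for every $n$ and every $v\in\HH^n$. Since $M_t(v)=M_1(v^t)$, uniqueness in law follows.

For existence, let $W$ be a white noise. The delayed equation
\begin{equation}\label{eq:delay}
X^T(p)=g(p)+\int_{\{q:\ s\le t-1/T\}}K(p,q)\,\sigma(q,X^T(q))\,W(dq)
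\end{equation}
is solved explicitly on successive time intervals of length $1/T$. Put $M^T_t(v)=\int_{E_t}v\,\sigma(q,X^T(q))\,W(dq)$. Conditions (i), (ii) and (iii) are immediate. The difference in (iv) has second moment at most $a_1\kappa(1/T)$. Lemma \ref{lem:limit} then provides a solution.
\end{proof}

\section{Proof of Theorem \ref{thm:clt}}\label{sec:proof2}

Equation \eqref{eq:limit} is \eqref{eq:main} with kernel $KA\Gamma$ and with $a=\Sigma$. Since $\Gamma\mu\ge\mu$ coordinatewise, (A3) implies (A2). So Theorem \ref{thm:uniq} applies to it. It remains to prove the convergence.

Let $\psi=\sum_{i\ge1}\phi^{*i}$. This function is integrable, and $\Id+\int\psi=\Gamma$. Let $M^j_t=N^j_t-\int_0^t\lambda^j_s\,ds$. By comparison with a linear Hawkes process, $\E|\lambda^j_t|\le c$ uniformly in $j$, $t$ and $T$. Solving the renewal equation $\lambda^j=\mu(Y^j)+\phi*\lambda^j+\phi*dM^j$, we get
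\begin{equation}\label{eq:lambda}
\lambda^j=\mu(Y^j)+\psi*\mu(Y^j)+\psi*dM^j .
\end{equation}
The first two terms are fixed by $J$, so $A$ annihilates them. Hence
\begin{equation}\label{eq:price}
dS^j_t=A\,dM^j_t+A\,(\psi*dM^j)(t)\,dt .
\end{equation}

For $p=(t,z)$ with $z\in Z_j$, put $X^T(p)=Y^j_{Tt}$ and $\lambda^T(p)=\lambda^j_{Tt}$. Both are set to $0$ outside the cells. For $v\in\HH^1$, define
$$M^T_t(v)=\sqrt{\tfrac{m_T}T}\,\sum_j\int_0^{Tt}(\Pi_Tv)\big(\tfrac sT,j\big)\,dM^j_s .$$

\begin{lemma}\label{lem:approx}
The pair $(M^T,X^T)$ is an approximate solution of \eqref{eq:limit}.
\end{lemma}

\begin{proof}
Since there are no common jumps,
$$\langle M^T(v)\rangle_t=\int_{E_t}(\Pi_Tv)\,\diag(\lambda^T)\,(\Pi_Tv)^\T dp .$$
This gives (i). Condition (iii) holds because $m_T/T\to0$.

We turn to (ii). As $\E|\lambda^T|\le c$ and $\Pi_Tv\to v$, we may replace $\Pi_Tv$ by $v$ in the bracket. It is then enough to show that
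$$\int_Ef(p)\,\big(\lambda^T(p)-\Gamma\mu(X^T(p))\big)\,dp\to0\quad\text{in }L^1(P)$$
for every $f\in L^1(E)$. By density we may take $f=\one_{[0,t]\times B}$ with $m(B)<\infty$. The part of $B$ outside the cells has measure tending to $0$. In the cell $Z_j$, formula \eqref{eq:lambda} gives
\begin{align*}
\int_0^t\big(\lambda^j_{Ts}-\Gamma\mu(Y^j_{Ts})\big)\,ds
={}&-\frac1T\int_0^{Tt}\Big(\int_{Tt-s}^\infty\psi\Big)\mu(Y^j_s)\,ds\\
&+\frac1T\int_0^{Tt}\psi(Tt-s)\,M^j_s\,ds .
\end{align*}
The first term is bounded by $cT^{-1}\int_0^T\int_s^\infty|\psi(u)|\,du\,ds$, which tends to $0$. The second is $O(T^{-1/2})$ in $L^2(P)$. Both bounds are uniform in $j$, and (ii) follows.

For (iv), let $v$ be a square integrable matrix function on $E$ with $d/2$ columns, and put
$$(U_Tv)(s,z)=v(s,z)A+\int_0^{T(1-s)}v\big(s+\tfrac uT,z\big)A\,\psi(u)\,du .$$
By Minkowski's inequality, $\|U_Tv\|\le c\|v\|$. By continuity of translations in $L^2$, $U_Tv\to vA\Gamma$. Formula \eqref{eq:price} and Fubini's theorem give
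$$X^T(p)=g^T(p)+M^T_1(U_TK^T_p).$$
For almost every $p$, (A4) implies $g^T(p)\to g(p)$ and $\|U_TK_p^T-K_pA\Gamma\|\to0$. Together with (i), this proves (iv).
\end{proof}

\begin{proof}[Completion of proof of Theorem \ref{thm:clt}]
By Lemmas \ref{lem:limit} and \ref{lem:approx} and by uniqueness in law, $M^T(v)$ converges in law to $\int_{E_\cdot}v\,\Sigma(Y)^{1/2}\,dW$ for every $v\in\HH^n$. In particular, $V^T=M^T(\one_{[0,1]\times B}\,\Id)$ is $C$-tight. Set $V^T_t=0$ for $t<0$. By \eqref{eq:price},
$$S^T_t(B)-A\Gamma V^T_t=A\int_0^\infty\psi(u)\,\big(V^T_{t-u/T}-V^T_t\big)\,du .$$
Split the integral at $u=\sqrt T$. The first part is controlled by the modulus of continuity of $V^T$ at scale $T^{-1/2}$. The second is controlled by $\sup|V^T|\int_{\sqrt T}^\infty|\psi|$. Both tend to $0$ in probability, uniformly in $t$, and the theorem follows.
\end{proof}

\section*{Appendix}

\subsection*{Proof of Corollaries \ref{cor:sve} and \ref{cor:she}}

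For a convolution kernel, $\kappa(\tau)\le\int_0^\tau|K|^2$, so (A1) holds. This proves Corollary \ref{cor:sve} when $b=0$. In general $\sigma^{-1}b$ is bounded, so Girsanov's theorem transforms solutions with drift into solutions without drift, and conversely. The density is a functional of the driftless pair $(X,M)$. Existence and uniqueness in law therefore carry over.

The mild form of \eqref{she} is \eqref{eq:main}, where $K$ is the heat kernel and $g$ is the heat flow of the initial condition. Here $\kappa(\tau)\le\int_0^\tau(4\pi s)^{-1/2}ds=\sqrt{\tau/\pi}$, and $a=\sigma^2$ satisfies (A2). For systems, $K$ is the heat kernel times the identity matrix. \qed

\subsection*{Proof of Corollary \ref{cor:loc}}

Let $\sigma_R(p,x)=\sigma(p,\pi_Rx)$, where $\pi_R$ is the projection onto the ball of radius $R$. This coefficient satisfies (A2). Let $M^R$ be attached to the corresponding solution.

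Consider any solution $(X,W)$ with bounded paths, and its local martingales $M(v)$. Let $\tau_R$ be the infimum of the times $t$ such that $|X|>R$ on a subset of $E_t$ of positive measure, with $\tau_R=1$ if there is none. This is a stopping time, and $P(\tau_R<1)\to0$ as $R\to\infty$.

Define $X^T(p)=X(p)$ when $t\le\tau_R$. For $t>\tau_R$, define $X^T(p)$ by \eqref{eq:delay}, with $\sigma_R$ in place of $\sigma$. Put $M^T_t(v)=\int_{E_t}v\,\sigma_R(q,X^T(q))\,W(dq)$. As in Section \ref{sec:proof1}, this is an approximate solution for $\sigma_R$. Hence $M^T_1(v)$ converges in law to $M^R_1(v)$. On $\{\tau_R=1\}$ we have $M^T=M$. So, for every continuous $h$ with $|h|\le1$,
$$\big|\E h(M_1(v))-\E h(M^R_1(v))\big|\le2P(\tau_R<1).$$
Thus $\E h(M_1(v))=\lim_R\E h(M_1^R(v))$, which does not depend on the solution. \qed

\subsection*{Proof of Propositions \ref{prop:rough} and \ref{prop:curve}}

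In both cases $A\Gamma=(1+\alpha)^{-1}(1,-1)$ and $\Sigma(y)=(1-\alpha)^{-1}\nu(y)\,\Id$. Hence $A\Gamma\Sigma\Gamma^\T A^\T=\sigma^2$, and only (A4) has to be checked.

In Proposition \ref{prop:rough}, $K^T(t,s)=T^{1/2-H}f(T(t-s))$ for $s<t$. This converges pointwise to $(t-s)^{H-1/2}$ and is dominated by a multiple of it. The convergence therefore holds in $L^2(ds)$.

In Proposition \ref{prop:curve}, the map $z\mapsto K((t,z),\cdot)$ is continuous into $L^2(E)$, and the contractions $\Pi_T$ converge strongly to the identity. So $\|K^T_p-K_p\|\to0$ for every $p$. \qed

\end{document}
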